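\documentclass[a4paper,reqno,11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\e}{\varepsilon}
\newcommand{\de}{\partial}
\newcommand{\Hau}{\mathcal{H}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\ub}{\overline{u}}
\newcommand{\ut}{\widetilde{u}}
\newcommand{\loc}{\mathrm{loc}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dive}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\spt}{spt}

\title[Boundary regularity for Oseen--Frank minimizers]{Complete boundary regularity for minimizers of the Oseen--Frank energy}
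\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\Omega\subset\R^3$ be a bounded Lipschitz domain, and let $u$ minimize the Oseen--Frank energy, with arbitrary positive elastic constants, among unit vector fields with trace $g\in H^1(\de\Omega)$. We show that $u$ has no singular points in a neighborhood of $\de\Omega$, and that it is H\"older continuous up to the boundary if $g\in W^{1,q}(\de\Omega)$ with $q>2$. No monotonicity formula is known for this energy. In its place, we slide $u$ along the rays issuing from an exterior point from which the boundary is visible. This gives an $L^2$ bound for the conormal derivative, which is scale invariant in dimension three. The result holds for all analytic, positive definite quadratic energies and all compact, simply connected analytic targets.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

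Let $\Omega\subset\R^3$ be a bounded Lipschitz domain. In the Oseen--Frank theory, a nematic or cholesteric liquid crystal filling $\Omega$ is described by a map $u\in H^1(\Omega;\Sph^2)$ that minimizes
\begin{multline}\label{eq:OF}
\int_\Omega \Big[k_1(\dive u)^2+k_2(u\cdot\curl u+q_0)^2+k_3|u\times\curl u|^2\\
+(k_2+k_4)\big(\tr(\nabla u)^2-(\dive u)^2\big)\Big]\,dx
\end{multline}
among maps with a given trace $g$. Here $k_1,k_2,k_3>0$ and $k_4,q_0\in\R$; see \cite{Ball} for background. The singular points of $u$ are the defects of the material. Our purpose is to prove that defects can neither lie on $\de\Omega$ nor accumulate there, whatever the values of the constants.

When $k_1=k_2=k_3$ and $q_0=0$, minimizers are harmonic maps. Their regularity theory \cite{SU1} rests on the identity
\begin{equation}\label{eq:mono}
\frac1{r_2}\int_{B_{r_2}}|\nabla u|^2-\frac1{r_1}\int_{B_{r_1}}|\nabla u|^2
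=2\int_{B_{r_2}\setminus B_{r_1}}\frac{|\de_r u|^2}{|x|}\,,
\end{equation}
which holds up to small errors at the points of a smooth boundary. There it is used in two ways:
\begin{itemize}
\item[(i)] it shows that blow-up limits are homogeneous of degree zero;
\item[(ii)] it thereby reduces regularity to the fact that a harmonic map on a hemisphere with constant boundary values is constant.
\end{itemize}
Along these lines, Schoen and Uhlenbeck \cite{SU2} proved that minimizing harmonic maps with regular data are regular at \emph{every} boundary point. Related results are due to Jost and Meier \cite{JM} for quadratic functionals with split coefficients, and to Hardt and Lin \cite{HL} for the $p$-energy in $C^1$ domains. Uniform versions with $H^1$ data were obtained by Almgren and Lieb \cite{AL}; see \cite{MMS} for higher dimensions.

For unequal elastic constants no substitute for \eqref{eq:mono} is known, and blow-up limits are not known to be homogeneous. Hardt, Kinderlehrer and Lin \cite{HKL1} proved \emph{partial} regularity, in the interior and at a sufficiently regular boundary, outside a closed set of zero length. In \cite{HKL2} they obtained universal energy bounds and lowered the dimension of the singular set below $1$. Small-energy estimates up to the boundary for the corresponding singular perturbations were later proved by Contreras and Lamy \cite{CL}. These results allow singular points on $\de\Omega$. To our knowledge, whether such points exist has remained open since \cite{HKL1}, even for smooth $\Omega$ and $g$. For general quasilinear elliptic systems, boundary singularities do occur \cite{Gia78}.

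Our construction resembles one of Leonardi and Vianello \cite{LV}, who study the relative perimeter in non-smooth domains. They build conical competitors whose vertex is not the boundary point under study, but a point outside the domain from which the boundary is \emph{visible}. At scale $r$ they displace the vertex by $o(r)$, so that monotonicity survives. We have no monotonicity to preserve, and we displace the vertex by a large multiple of $r$. Then every Lipschitz boundary is strictly visible, and a dilation about the vertex opens a collar of uniform thickness outside $\Omega$. In \cite{LV} the part of the cone lying outside the domain is discarded. Here it provides the room for a variation that does not vanish on $\de\Omega$.

\subsection{The setting and the results}
We work with energies of the form
\[
\int_\Omega\big[\langle A(u)\nabla u,\nabla u\rangle+\langle b(u),\nabla u\rangle+c(u)\big]\,dx\,,\qquad u\in H^1(\Omega;N)\,,
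\]
where $N$ is a compact, simply connected, real-analytic manifold and $A$ is analytic and positive definite. Up to a null Lagrangian, \eqref{eq:OF} is of this type.

At a boundary point of $\Omega\subset\R^3$ we consider three scale-invariant quantities. The first is the renormalized energy $E(r)$. The second, $D(r)$, measures the energy of $g$ and the lower order terms. The third is
\[
F(r)=\int_{\Gamma_r}|\sigma|^2\,d\Hau^2\,,
\]
where $\Gamma_r$ is a boundary patch of size $r$ and $\sigma$ is the conormal derivative of $u$. A priori $\sigma$ is only a distribution. The off-centric comparison shows that it is a function, and that
\begin{equation}\label{eq:intro1}
F(r)\le C\big(E(4r)+D(4r)\big)
\end{equation}
(Theorem \ref{thm:flux}). Conversely, compactness and analytic continuation give, for every $\e>0$,
\begin{equation}\label{eq:intro2}
E(r)\le \e E(4r)+C_\e\big(F(2r)-F(r)+D(4r)\big)
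\end{equation}
(Proposition \ref{prop:cauchy}). The point is that $F$ is both scale invariant and monotone, since it is the mass of a fixed measure. Thus \eqref{eq:intro1} and \eqref{eq:intro2} can be combined by hole filling, and the energy decays at every boundary point, with no smallness assumption (Theorem \ref{thm:decay}).

The main result, Theorem \ref{thm:main}, follows. If $g\in H^1(\de\Omega;N)$, all minimizers are smooth in a fixed interior neighborhood of $\de\Omega$. If $g\in W^{1,q}(\de\Omega;N)$ with $q>2$, they are uniformly H\"older continuous in its closure. Corollary \ref{cor:OF} is the case of \eqref{eq:OF}. For general Lipschitz domains the statement appears to be new even for harmonic maps. In dimension $n\ge4$ we obtain a partial result: the energy density vanishes at $\Hau^{n-3}$-almost every boundary point (Theorem \ref{thm:higher}). We do not address the discreteness of the interior singular set.

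Several ingredients have precedents. Inequality \eqref{eq:intro1} is a nonlinear Rellich--Ne\v{c}as estimate \cite{Necas}, and Savar\'e \cite{Savare} compared minimizers with their translates in Lipschitz domains. For linear systems with constant coefficients, the passage from Rellich estimates to H\"older continuity in three-dimensional Lipschitz domains goes back to Dahlberg and Kenig \cite{DK}. The combination of a vanishing normal derivative with unique continuation is familiar from nonexistence theorems for harmonic maps, see \cite{KW}. Displaced centers are also used in boundary unique continuation \cite{KN,Tolsa}. Lemmas \ref{lem:proj} and \ref{lem:cacc} and Proposition \ref{prop:eps} are variants of results in \cite{HKL1,HKL2,HL}. We include their proofs because we need them in Lipschitz domains and for maps that are not known to be minimizing.

\section{Preliminaries}

Let $n\ge3$. We write $x=(x',x_n)\in\R^{n-1}\times\R$, and denote by $B_r(x)$ and $B'_r(x')$ the open balls of $\R^n$ and $\R^{n-1}$. We fix a compact, connected, simply connected, real-analytic submanifold $N\subset\R^m$ without boundary. The nearest point projection, defined near $N$, is denoted by $\Pi$. For $z\in N$, $P(z)=D\Pi(z)$ is the orthogonal projection onto $T_zN$.

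For $z\in N$, $\xi\in\R^{m\times n}$ and $\kappa\ge0$ we set
\[
W_\kappa(z,\xi)=\langle A(z)\xi,\xi\rangle+\kappa\langle b(z),\xi\rangle+\kappa^2c(z)\,,\qquad
\cE_\kappa(u;U)=\int_UW_\kappa(u,\nabla u)\,dx\,.
\]
We assume that $A(z)$ is a symmetric, positive definite operator on $\R^{m\times n}$ depending analytically on $z$, and that $b$ and $c$ are smooth. In particular
\begin{equation}\label{eq:growth}
C^{-1}|\xi|^2-C\kappa^2\le W_\kappa(z,\xi)\le C(|\xi|^2+\kappa^2)\,.
\end{equation}
The parameter $\kappa$ keeps track of scaling: replacing $u$ by $u(r\,\cdot)$ replaces $\kappa$ by $\kappa r$. Unless stated otherwise, constants depend only on $n,N,A,b,c$ and on the Lipschitz bound $L$ of Section \ref{sec:min}.

Given $u\in H^1(U;N)$ and $\varphi\in H^1\cap L^\infty(U;\R^m)$, the first variation is
\begin{align}
\delta\cE_\kappa(u;U)[\varphi]&=\frac{d}{dt}\Big|_{t=0}\cE_\kappa(\Pi(u+t\varphi);U)\nonumber\\
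&=\int_U\big\langle 2A(u)\nabla u+\kappa b(u),P(u)\nabla\varphi\big\rangle+\big\langle Q_\kappa(u,\nabla u),\varphi\big\rangle\,dx\,.\label{eq:first}
\end{align}
Here $Q_\kappa(z,\xi)$ is continuous in $(\kappa,z,\xi)$ and $|Q_\kappa(z,\xi)|\le C(|\xi|^2+\kappa^2)$. Differentiating once more in $t$ we find that, if $\|\varphi\|_\infty$ is small,
\begin{multline}\label{eq:second}
\cE_\kappa(\Pi(u+\varphi);U)\le\cE_\kappa(u;U)+\delta\cE_\kappa(u;U)[\varphi]\\
+C\int_U|\nabla\varphi|^2+|\varphi|^2(|\nabla u|^2+\kappa^2)\,dx\,.
\end{multline}
We call $u$ a \emph{weak solution} in $U$ if \eqref{eq:first} vanishes for all $\varphi\in C^\infty_c(U;\R^m)$. By approximation it then vanishes for all $\varphi\in H^1_0\cap L^\infty$.

We shall use the following classical facts.
\begin{itemize}
\item[(F1)] Weak solutions $v$ of a homogeneous, strongly elliptic second order system with constant coefficients are analytic, and satisfy $\sup_{B_{1/2}}|\nabla v|\le C\|\nabla v\|_{L^2(B_1)}$.
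\item[(F2)] A H\"older continuous weak solution $u$ is smooth, and it is analytic if $\kappa=0$. Indeed, in an analytic chart of $N$ it solves a strongly elliptic system with quadratic growth; see \cite[Chapter VI]{GiaBook} and \cite[Chapter 6]{Morrey}.
\item[(F3)] If $f\in L^1_\loc(\R^d)$ and $0\le s<d$, then $r^{-s}\int_{B_r(x)}|f|\to0$ as $r\to0$ for $\Hau^s$-almost every $x$; see \cite[Section 2.4]{EG}.
\item[(F4)] A relatively closed $\Hau^{n-1}$-null set does not disconnect a connected open subset of $\R^n$.
\end{itemize}

\subsection{Projection and linearization}
The first lemma is the only place where simple connectedness is needed.

\begin{lemma}\label{lem:proj}
Let $B$ be a ball, let $v\in H^1(B;\R^m)$ take values in the convex hull of $N$, and set $S=\{v\notin N\}$. There is $w\in H^1(B;N)$ with $w=v$ a.e.\ in $B\setminus S$ and
\[
\int_S|\nabla w|^2\le C\int_S|\nabla v|^2\,.
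\]
\end{lemma}

\begin{proof}
By \cite[Lemma 6.1]{HL} there are a compact Lipschitz polyhedron $Y$ of dimension at most $m-3$ and a locally Lipschitz retraction $\mathsf R:\R^m\setminus Y\to N$, smooth near $N$, with $\nabla\mathsf R\in L^2_\loc(\R^m)$. For $N=\Sph^2$ one takes $\mathsf R(y)=y/|y|$. If $|a|<a_0$ with $a_0$ small, $\mathsf R_a=\mathsf R(\cdot-a)$ restricts to a diffeomorphism of $N$ whose inverse is uniformly Lipschitz.

Choose uniformly bounded smooth maps $v_j\to v$, in $H^1$ and a.e. For a.e.\ $a$ the closed set $\{v_j-a\in Y\}$ has locally finite $\Hau^{n-3}$ measure, so it is removable. By Fubini's theorem, for $T=B$ and $T=S$,
\[
\int_{|a|<a_0}\int_T|\nabla(\mathsf R_a\circ v_j)|^2\,dx\,da\le C\int_T|\nabla v_j|^2\,dx\,.
\]
For a.e.\ $a$ we also have $\mathsf R_a\circ v_j\to\mathsf R_a\circ v$ a.e. Fatou's lemma and lower semicontinuity give an $a$ such that $\mathsf R_a\circ v\in H^1(B;N)$ and $\int_S|\nabla(\mathsf R_a\circ v)|^2\le C\int_S|\nabla v|^2$. We take $w=(\mathsf R_a|_N)^{-1}\circ\mathsf R_a\circ v$.
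\end{proof}

\begin{lemma}\label{lem:lin}
Let $U$ be a ball or a cylinder and let $U'\subset U$ be open. Let $u_k\in H^1(U;N)$, $\kappa_k\ge0$ and $0<e_k\to0$ satisfy
\[
\int_U|\nabla u_k|^2+\kappa_k^2=O(e_k^2)\,,\qquad
\delta\cE_{\kappa_k}(u_k;U)[\varphi]=o(e_k)\quad\text{for all }\varphi\in C^\infty_c(U';\R^m)\,.
\]
Then, along a subsequence, there are $z_k\to z$ in $N$ such that $v_k=(u_k-z_k)/e_k$ converges, weakly in $H^1(U)$ and strongly in $L^2(U)$, to a map $v:U\to T_zN$ with
\begin{equation}\label{eq:linsys}
\int\langle A(z)\nabla v,\nabla\varphi\rangle\,dx=0\qquad\text{for all }\varphi\in C^\infty_c(U';T_zN)\,.
\end{equation}
\end{lemma}

\begin{proof}
Let $z_k\in N$ be a point nearest to the mean value of $u_k$. By the Poincar\'e inequality, $v_k$ is bounded in $H^1(U)$. Hence we may assume that $z_k$, $v_k$ and $\kappa_k/e_k$ converge, and that $u_k\to z$ a.e. Since $|(I-P(z_k))v_k|\le Ce_k|v_k|^2$, the limit $v$ takes values in $T_zN$.

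Now divide \eqref{eq:first} by $e_k$. The term containing $Q_{\kappa_k}$ is $O(e_k)$. The term containing $b$ converges to a multiple of $\int\langle b(z),\nabla\varphi\rangle=0$. The remaining term converges to twice the integral in \eqref{eq:linsys}.
\end{proof}

\section{Local minimality}\label{sec:min}

In this section and in the next two, $L\ge1$ is fixed, $\omega:\R^{n-1}\to\R$ is $L$-Lipschitz with $\omega(0)=0$, and $\Omega=\{x_n>\omega(x')\}$. We put
\[
\cC_r=B'_r\times(-2Lr,2Lr)\,,\qquad\Omega_r=\Omega\cap\cC_r\,,\qquad\Gamma_r=\de\Omega\cap\cC_r\,.
\]
The set $\Omega_r$ is a connected Lipschitz domain, and $\Gamma_r$ is the graph of $\omega$ over $B'_r$.

\begin{definition}\label{def:min}
A map $u\in H^1(\Omega_R;N)$ is a \emph{local minimizer} in $\cC_R$, with parameter $\kappa$, if:
\begin{itemize}
\item[(M1)] $\cE_\kappa(u;\Omega_R)\le\cE_\kappa(v;\Omega_R)$ for all $v\in H^1(\Omega_R;N)$ with $v-u\in H^1_0(\Omega_R)$;
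\item[(M2)] the trace $g$ of $u$ on $\Gamma_R$ is such that $\gamma(x')=g(x',\omega(x'))$ belongs to $H^1(B'_R)$.
\end{itemize}
\end{definition}

A local minimizer is a weak solution in $\Omega_R$. We set $G(x)=\gamma(x')$, and denote by $\ub\in H^1(\cC_R;N)$ the map equal to $u$ in $\Omega_R$ and to $G$ elsewhere. For $0<r\le R$ we define
\[
E(r)=r^{2-n}\int_{\cC_r}|\nabla\ub|^2\,dx\,,\qquad D(r)=r^{3-n}\int_{B'_r}|\nabla\gamma|^2\,dx'+\kappa^2r^2\,.
\]
Both quantities are invariant under the natural rescaling.

\subsection{Energy estimates}

\begin{lemma}\label{lem:cacc}
There is $C_0$ such that, if $u$ is a local minimizer in $\cC_R$, $B_{4\rho}(x)\subset\cC_R$ and $a\in\R^m$, then
\begin{equation}\label{eq:cacc}
\int_{B_\rho(x)}|\nabla\ub|^2\le C_0\int_{B_{4\rho}(x)}\Big(\frac{|\ub-a|^2}{\rho^2}+|\nabla G|^2+\kappa^2\Big)\,.
\end{equation}
The term $|\nabla G|^2$ can be omitted if $B_{4\rho}(x)\subset\Omega$. Moreover, for $2r\le R$,
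\begin{equation}\label{eq:cacc2}
E(r)\le Cr^{-n}\int_{\cC_{2r}}|\ub-a|^2+CD(2r)\,,\qquad E(r)\le C\big(1+D(2r)\big)\,.
\end{equation}
\end{lemma}

\begin{proof}
All balls are centered at $x$. Let $f$ be the mean value of $\ub$ on $B_{2\rho}$ if $B_{2\rho}\subset\Omega$, and let $f=G$ otherwise. For $\rho\le s<t\le2\rho$ choose $\zeta\in C^\infty_c(B_t;[0,1])$ with $\zeta=1$ on $B_s$ and $|\nabla\zeta|\le2/(t-s)$.

The map $v=\ub+\zeta(f-\ub)$ equals $\ub$ outside $\Omega\cap\spt\zeta$. Hence the map $w$ given by Lemma \ref{lem:proj} on $B_{2\rho}$, extended by $\ub$, is admissible in (M1). By \eqref{eq:growth},
\begin{align*}
\int_{B_s}|\nabla\ub|^2&\le C\int_{B_t}\big(|\nabla v|^2+\kappa^2\big)\\
&\le C\int_{B_t\setminus B_s}|\nabla\ub|^2+C\int_{B_{2\rho}}\Big(\frac{|\ub-f|^2}{(t-s)^2}+|\nabla f|^2+\kappa^2\Big)\,.
\end{align*}
We add $C\int_{B_s}|\nabla\ub|^2$ to both sides and apply the usual iteration lemma \cite[Chapter V, Lemma 3.1]{GiaBook}. This gives
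\[
\int_{B_\rho}|\nabla\ub|^2\le C\int_{B_{2\rho}}\big(\rho^{-2}|\ub-f|^2+|\nabla f|^2+\kappa^2\big)\,.
\]
If $B_{2\rho}\subset\Omega$ we are done, because the mean value minimizes $a\mapsto\int_{B_{2\rho}}|\ub-a|^2$. Otherwise $|B_{4\rho}\setminus\Omega|\ge C^{-1}\rho^n$ by the exterior cone property. Since $G=\ub$ on that set, the Poincar\'e inequality yields
\[
\int_{B_{4\rho}}|G-a|^2\le C\int_{B_{4\rho}}|\ub-a|^2+C\rho^2\int_{B_{4\rho}}|\nabla G|^2\,,
\]
and \eqref{eq:cacc} follows. To obtain \eqref{eq:cacc2}, we cover $\cC_r$ by a bounded number of balls of radius $r/4$, and recall that $N$ is bounded.
\end{proof}

\subsection{Regularity for small energy}
We shall meet limit maps that solve the Euler--Lagrange system across $\de\Omega$, but are not known to be minimizing there. This motivates the next definition.

\begin{definition}
A \emph{Caccioppoli solution} in an open set $U$, with parameter $\kappa$, is a weak solution $u\in H^1(U;N)$ that satisfies \eqref{eq:cacc}, without the term $|\nabla G|^2$, whenever $B_{4\rho}(x)\subset U$ and $a\in\R^m$.
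\end{definition}

By Lemma \ref{lem:cacc}, a local minimizer in $\cC_R$ is a Caccioppoli solution in $\Omega_R$. We write
\[
e(x,\rho)=\rho^{2-n}\int_{B_\rho(x)}|\nabla u|^2+\kappa^2\rho^2\,.
\]

\begin{proposition}\label{prop:eps}
There is $\e_0>0$ with the following property. If $u$ is a Caccioppoli solution in $B_r(x)$ and $e(x,r)\le\e_0$, then
\begin{equation}\label{eq:intdecay}
e(y,\rho)\le C\,\frac{\rho}{r}\,e(x,r)\qquad\text{for all }y\in B_{r/2}(x),\ 0<\rho\le r/2\,.
\end{equation}
In $B_{r/4}(x)$ the map $u$ has $C^{0,1/2}$ seminorm at most $Cr^{-1/2}$, it is smooth, and it is analytic if $\kappa=0$.
\end{proposition}

\begin{proof}
We claim that, for a suitable $\vartheta\in(0,1/8)$, one has $e(0,\vartheta)\le\vartheta\,e(0,1)$ for all Caccioppoli solutions in $B_1$ with $e(0,1)$ small enough. Suppose that this fails along a sequence $u_k$ with $e_k^2:=e_{u_k}(0,1)\to0$, and let $z_k$ and $v$ be given by Lemma \ref{lem:lin}. By \eqref{eq:cacc} with $a=z_k+e_kv(0)$, and by (F1),
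\[
\vartheta\le\limsup_k\frac{e_{u_k}(0,\vartheta)}{e_k^2}\le C\vartheta^{-n}\int_{B_{4\vartheta}}|v-v(0)|^2+C\vartheta^2\le C\vartheta^2\,.
\]
The constant does not depend on $\vartheta$, so this is false for small $\vartheta$, and the claim holds.

Since $e(y,r/2)\le2^{n-2}e(x,r)$, rescaling and iterating the claim gives \eqref{eq:intdecay}. The other assertions follow from Morrey's growth lemma and (F2).
\end{proof}

\section{Strict visibility and the boundary flux}

We now choose the off-centric vertex. At unit scale we set
\[
\ell=24L\,,\qquad V=-\ell e_n\,,\qquad X(x)=\frac{x-V}{\ell}\,,\qquad\varrho(x)=x_n-\omega(x')\,.
\]
In $\cC_4$ we have $|x_n-\langle x',\nabla\omega(x')\rangle|\le12L$, hence
\begin{equation}\label{eq:visible}
\langle X,\nabla\varrho\rangle=1+\frac{x_n-\langle x',\nabla\omega(x')\rangle}{\ell}\ge\frac12\qquad\text{a.e.\ in }\cC_4\,.
\end{equation}
Thus, inside the convex set $\cC_4$, the height $\varrho$ increases at a rate bounded from below along almost every ray issuing from $V$. By continuity the same is true along every ray. In particular, each ray crosses $\Gamma_4$ at most once, passing from the complement into $\Omega$. This is a strict form of the visibility condition (V3) of \cite{LV}.

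\subsection{An off-centric conical collar}

\begin{lemma}\label{lem:collar}
There is $t_0=t_0(n,L)>0$ such that $\Psi(y,t)=y+tX(y)$ maps $\Gamma_3\times(-t_0,t_0)$ onto an open set $T\subset\cC_4$. The map $\Psi$ is bi-Lipschitz, with constants depending only on $n$ and $L$, and $\Psi(y,t)\in\Omega$ if and only if $t>0$.
\end{lemma}

\begin{proof}
Clearly $\Psi$ is Lipschitz, and the last assertion follows from \eqref{eq:visible}. Let $x=\Psi(y,t)$ and $\hat x=\Psi(\hat y,s)$. Then
\[
y=V+\lambda(x-V)\,,\qquad\hat y=V+\hat\lambda(\hat x-V)\,,
\]
where $\lambda=(1+t/\ell)^{-1}$ and $\hat\lambda=(1+s/\ell)^{-1}$. The point $p=V+\hat\lambda(x-V)$ lies on the ray through $y$, and it belongs to $\cC_4$ if $t_0$ is small. Since $\varrho(y)=\varrho(\hat y)=0$, \eqref{eq:visible} gives
\[
|\lambda-\hat\lambda|\le C|\varrho(p)-\varrho(y)|=C|\varrho(p)-\varrho(\hat y)|\le C|x-\hat x|\,.
\]
Therefore $|t-s|+|y-\hat y|\le C|x-\hat x|$. The image is open by invariance of domain.
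\end{proof}

We denote by $\tau$ the Lipschitz function on $T$ defined by $\tau(\Psi(y,t))=t$. Given a local minimizer $u$ in $\cC_4$, its \emph{conical extension} is the map $\ut\in H^1(\Omega_4\cup T;N)$ with
\[
\ut=u\quad\text{in }\Omega_4\,,\qquad\ut(\Psi(y,t))=g(y)\quad\text{for }-t_0<t\le0\,.
\]
By Lemma \ref{lem:collar}, for $0<h<t_0$,
\begin{equation}\label{eq:collar}
\int_{\{-h<\tau\le0\}}\big(|\nabla\ut|^2+\kappa^2\big)\le Ch\,D(4)\,.
\end{equation}

\subsection{The conormal derivative is square integrable}

\begin{theorem}[Flux inequality]\label{thm:flux}
Let $u$ be a local minimizer in $\cC_4$. There is a unique $\sigma\in L^2(\Gamma_1;\R^m)$ such that
\begin{equation}\label{eq:sigma}
\delta\cE_\kappa(u;\Omega_4)[\varphi]=\int_{\de\Omega}\langle\sigma,\varphi\rangle\,d\Hau^{n-1}
\end{equation}
for all $\varphi\in C^\infty_c(\cC_1;\R^m)$. Moreover,
\[
\int_{\Gamma_1}|\sigma|^2\,d\Hau^{n-1}\le C\big(E(4)+D(4)\big)\,.
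\]
\end{theorem}

\begin{proof}
Fix $\varphi\in C^\infty_c(\cC_1;\R^m)$. We write $\Lambda(\varphi)$ for the left-hand side of \eqref{eq:sigma}, and $\|\varphi\|$ for the norm of $\varphi$ in $L^2(\Gamma_1)$. Below, $h>0$ tends to $0$. The terms $o(h)$ may depend on $u$ and $\varphi$, while the constants $C$ do not.

We first perturb $\ut$ across the boundary. Let
\[
\psi_h=(h-|\tau|)_+\,\varphi\quad\text{in }T\,,\qquad\psi_h=0\quad\text{elsewhere}\,,\qquad w_h=\Pi(\ut+\psi_h)\,.
\]
For small $h$, the map $\psi_h$ is Lipschitz and $w_h$ is well defined. We have $|\psi_h|\le h|\varphi|$, and $|\nabla\psi_h|\le C|\varphi|+h|\nabla\varphi|$ on $\{|\tau|<h\}$. Lemma \ref{lem:collar} and the continuity of $\varphi$ then give
\begin{equation}\label{eq:psi}
\int|\nabla\psi_h|^2\le Ch\|\varphi\|^2+o(h)\,.
\end{equation}
The map $\psi_h-h\varphi$ vanishes on $\de\Omega_4$, and $u$ is a weak solution in $\Omega_4$. Hence $\delta\cE_\kappa(u;\Omega_4)[\psi_h]=h\Lambda(\varphi)$. From \eqref{eq:second} and \eqref{eq:psi} we get
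\begin{equation}\label{eq:inside}
\cE_\kappa(w_h;\Omega_4)\le\cE_\kappa(u;\Omega_4)+h\Lambda(\varphi)+Ch\|\varphi\|^2+o(h)\,.
\end{equation}
On the exterior side, \eqref{eq:collar} and \eqref{eq:psi} yield
\begin{equation}\label{eq:outside}
\int_{\{-h<\tau\le0\}}\big(|\nabla w_h|^2+\kappa^2\big)\le Ch\big(D(4)+\|\varphi\|^2\big)+o(h)\,.
\end{equation}

Next we restore the boundary values by sliding along the rays. Fix $\eta\in C^\infty_c(\cC_3;[0,1])$ with $\eta=1$ on $\cC_2$, and set
\[
\Phi_h(x)=x-h\,\eta(x)X(x)\,.
\]
For small $h$ this is a diffeomorphism of $\R^n$, equal to the identity outside $\cC_3$, with $|D\Phi_h-I|\le Ch$. It maps each ray from $V$ increasingly onto itself. By visibility,
\[
\Phi_h(\Omega_4)=\Omega_4\cup S_h\,,\qquad S_h=\{\Psi(y,t):\ y\in\Gamma_3,\ -h\eta(y)<t\le0\}\,.
\]

We claim that $v_h=w_h\circ\Phi_h$ is admissible in (M1). It coincides with $u$ in $\Omega_4\setminus\cC_3$, so we only have to check its trace on $\Gamma_3$. Let $x=\Psi(y,t)$ with $-t_0/2<t\le0$. The point $\Phi_h(x)$ lies on the same ray, closer to $V$, so that $\ut(\Phi_h(x))=\ut(x)$. If $\Phi_h(x)\in\spt\varphi$, then $\eta(x)=1$ and
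\[
\tau(\Phi_h(x))=-h+t(1-h/\ell)\le-h\,.
\]
Thus $\psi_h(\Phi_h(x))=0$ in all cases. This shows that $v_h=\ut$ on $\{-t_0/2<\tau\le0\}$. Both maps are of class $H^1$ across $\Gamma_3$, so they have the same trace there, as claimed.

By minimality and a change of variables,
\[
\cE_\kappa(u;\Omega_4)\le\cE_\kappa(v_h;\Omega_4)\le\cE_\kappa(w_h;\Omega_4)+\cE_\kappa(w_h;S_h)+Ch\int_{\Omega_4\cup S_h}\big(|\nabla w_h|^2+\kappa^2\big)\,.
\]
By \eqref{eq:psi} and \eqref{eq:outside}, the last integral is at most $C(E(4)+D(4))+o(1)$. We insert \eqref{eq:inside} and \eqref{eq:outside}, divide by $h$, and let $h\to0$. The result is
\[
0\le\Lambda(\varphi)+C\|\varphi\|^2+C\big(E(4)+D(4)\big)\,.
\]
Replacing $\varphi$ by $s\varphi$ and optimizing over $s\in\R$, we find
\[
|\Lambda(\varphi)|^2\le C\big(E(4)+D(4)\big)\|\varphi\|^2\,.
\]
The restrictions of the test functions are dense in $L^2(\Gamma_1;\R^m)$, so the Riesz representation theorem concludes the proof.
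\end{proof}

\begin{remark}\label{rem:flux}
Let $u$ be a local minimizer in $\cC_R$. After a translation and a rescaling, Theorem \ref{thm:flux} applies near every point of $\Gamma_R$. By uniqueness and a partition of unity, there is a single $\sigma\in L^2_\loc(\Gamma_R;\R^m)$ that represents $\delta\cE_\kappa(u;\Omega_R)$ on $C^\infty_c(\cC_R;\R^m)$. The flux of $u(r\,\cdot)$ is $r\sigma(r\,\cdot)$. Hence the quantity
\[
F(r)=r^{3-n}\int_{\Gamma_r}|\sigma|^2\,d\Hau^{n-1}
\]
is scale invariant, and
\begin{equation}\label{eq:flux}
F(r)\le C\big(E(4r)+D(4r)\big)\qquad\text{for }4r\le R\,.
\end{equation}
\end{remark}

\section{Decay of the energy at the boundary}

The next proposition is a converse to \eqref{eq:flux}. It involves the flux only on an annulus, and it does not require the energy to be small.

\begin{proposition}\label{prop:cauchy}
For all $\e,M>0$ there is $C_{\e,M}$ such that every local minimizer in $\cC_4$ with $E(4)\le M$ satisfies
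\[
E(1)\le\e E(4)+C_{\e,M}\Big(\int_{\Gamma_2\setminus\Gamma_1}|\sigma|^2\,d\Hau^{n-1}+D(4)\Big)\,.
\]
\end{proposition}

\begin{proof}
Suppose not. Then there are $L$-Lipschitz functions $\omega_k$, with epigraphs $\Omega^k$, and local minimizers $u_k$, with parameters $\kappa_k$, that violate the inequality with constant $k$. Set $e_k^2=E_k(4)\le M$. Since $E_k(1)\le4^{n-2}e_k^2$, we have $e_k>0$ and
\begin{equation}\label{eq:contra}
E_k(1)>\e\,e_k^2\,,\qquad\int_{\Gamma^k_2\setminus\Gamma^k_1}|\sigma_k|^2\,d\Hau^{n-1}+D_k(4)=o(e_k^2)\,.
\end{equation}
We pass to subsequences without relabeling. We may assume that $e_k$ converges, and that $\omega_k\to\omega$ locally uniformly. Let $\Omega$ be the epigraph of $\omega$, and define
\[
O=\{x\in\cC_2:\ |x'|>1\}\,,\qquad U=\Omega_4\cup O\,.
\]
The open set $U$ is connected, and $U\setminus\overline\Omega\ne\emptyset$. By \eqref{eq:contra},
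\begin{equation}\label{eq:ext}
e_k^{-1}\nabla\ub_k\to0\qquad\text{in }L^2_\loc(\cC_4\setminus\overline\Omega)\,.
\end{equation}
We also have
\begin{equation}\label{eq:approx}
\delta\cE_{\kappa_k}(\ub_k;\cC_4)[\varphi]=o(e_k)\qquad\text{for all }\varphi\in C^\infty_c(U;\R^m)\,.
\end{equation}
Indeed, by a partition of unity we may suppose that $\varphi$ is supported either in $\Omega_4$ or in $O$. In the first case the left-hand side vanishes for large $k$. In the second case, the contribution of $\Omega^k$ is $\int\langle\sigma_k,\varphi\rangle\,d\Hau^{n-1}$. By \eqref{eq:first}, the contribution of its complement is at most $C_\varphi(D_k(4)^{1/2}+D_k(4))$. Both are $o(e_k)$ by \eqref{eq:contra}.

\smallskip
\emph{Case 1: $e_k\to0$.} We apply Lemma \ref{lem:lin} to $\ub_k$ on $\cC_4$. By \eqref{eq:approx} and (F1), the limit $v$ is analytic in $U$. By \eqref{eq:ext}, $\nabla v=0$ in $\cC_4\setminus\overline\Omega$. Since $U$ is connected, $\nabla v=0$ also in $U$, so $v$ is constant in $\cC_4$. Now \eqref{eq:cacc2}, with $a=z_k+e_kv$, gives
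\[
\frac{E_k(1)}{e_k^2}\le C\int_{\cC_2}|v_k-v|^2+C\,\frac{D_k(2)}{e_k^2}\longrightarrow0\,.
\]
This contradicts \eqref{eq:contra}.

\smallskip
\emph{Case 2: $\lim_ke_k>0$.} We may assume that $\ub_k\to u$ weakly in $H^1(\cC_4)$, strongly in $L^2(\cC_4)$ and a.e., and that $|\nabla\ub_k|^2dx$ converges weakly to a Radon measure $\mu$ on $\cC_4$. Note that $\kappa_k\to0$ and $\nabla G_k\to0$ in $L^2(\cC_4)$. Passing to the limit in \eqref{eq:cacc}, we get
\begin{equation}\label{eq:mu}
\int_{B_\rho(x)}|\nabla u|^2\le\mu(B_\rho(x))\le\frac{C_0}{\rho^2}\int_{B_{4\rho}(x)}|u-a|^2
\end{equation}
whenever $B_{4\rho}(x)\subset\cC_4$ and $a\in\R^m$. By the Poincar\'e inequality,
\begin{equation}\label{eq:mu2}
\mu(B_\rho(x))\le C\int_{B_{4\rho}(x)}|\nabla u|^2\,.
\end{equation}
If $K\subset\cC_4$ is compact, we cover it by balls of radius $\rho$ whose fourfold dilates have bounded overlap. Letting $\rho\to0$ gives $\mu(K)\le C\int_K|\nabla u|^2$. So $\mu$ is absolutely continuous with respect to the Lebesgue measure.

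We next show that the convergence is strong. Let $Z$ be the set of points $x\in\cC_4$ at which $\rho^{2-n}\int_{B_\rho(x)}|\nabla u|^2$ does not tend to $0$ as $\rho\to0$. By (F3), $\Hau^{n-2}(Z)=0$. If $x\in\Omega_4\setminus Z$, then \eqref{eq:mu2} provides a radius $\rho$ such that Proposition \ref{prop:eps} applies to $u_k$ in $B_\rho(x)$ for all large $k$. Hence $u_k\to u$ uniformly in $B=B_{\rho/4}(x)$. We test the equation of $u_k$ with $\zeta(u_k-u)$, where $0\le\zeta\in C^\infty_c(B)$. By \eqref{eq:first} and the uniform convergence,
\[
\int\zeta\,\big\langle A(u_k)\nabla u_k,\nabla u_k-P(u_k)\nabla u\big\rangle\to0\,.
\]
In $L^2(B)$ we have $P(u_k)\nabla u\to\nabla u$ and $A(u_k)\nabla u\to A(u)\nabla u$ strongly, and $\nabla u_k\to\nabla u$ weakly. Therefore
\[
\int\zeta\,\big\langle A(u_k)(\nabla u_k-\nabla u),\nabla u_k-\nabla u\big\rangle\to0\,,
\]
and $u_k\to u$ in $H^1_\loc(B)$. Together with \eqref{eq:ext}, this shows that $\mu=|\nabla u|^2dx$ on an open set of full measure. By absolute continuity the identity holds on all of $\cC_4$. Consequently $\ub_k\to u$ in $H^1_\loc(\cC_4)$.

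We can now pass to the limit in \eqref{eq:approx}. In view of \eqref{eq:mu}, $u$ is a Caccioppoli solution in $U$ with $\kappa=0$. Let $U_0\subset U$ be the open set where $u$ is analytic. By Proposition \ref{prop:eps} we have $U\setminus U_0\subset Z$, so $U_0$ is connected by (F4). By \eqref{eq:ext}, $\nabla u=0$ in $\cC_4\setminus\overline\Omega$, which meets $U_0$. Hence $\nabla u=0$ in $U_0$, and thus a.e.\ in $\cC_4$. The strong convergence gives $E_k(1)\to0$, which again contradicts \eqref{eq:contra}.
\end{proof}

When $n=3$, the functions $F$ and $D$ are non-decreasing, and the flux on an annulus is an increment of $F$. This is the only point where the dimension matters.

\begin{theorem}[Decay inequality]\label{thm:decay}
Let $n=3$. There are $\theta\in(0,1)$ and $C_1,C_2>0$ with the following property. If $u$ is a local minimizer in $\cC_R$ with $D(R)\le1$, then $H=E+(1+C_1)F$ satisfies $H(R/8)\le C_2$ and
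\begin{equation}\label{eq:decay}
H(r)\le\theta H(16r)+C_1D(16r)\qquad\text{for all }0<r\le R/128\,.
\end{equation}
\end{theorem}

\begin{proof}
By \eqref{eq:cacc2} there is a constant $M$ with $E(r)\le M$ for all $r\le R/2$. Let $r\le R/128$. From \eqref{eq:flux} and $E(r)\le4E(4r)$ we get
\[
E(r)+F(r)\le C_3\big(E(4r)+D(4r)\big)\,.
\]
Proposition \ref{prop:cauchy}, at scale $4r$ and with $\e=1/(2C_3)$, gives
\[
E(4r)\le\frac{1}{2C_3}E(16r)+C\big(F(8r)-F(4r)+D(16r)\big)\,.
\]
By the monotonicity of $F$ and $D$, there is then a constant $C_1$ such that
\[
E(r)+F(r)\le\tfrac12E(16r)+C_1\big(F(16r)-F(r)+D(16r)\big)\,.
\]
Adding $C_1F(r)$ to both sides proves \eqref{eq:decay}, with $\theta=\max\{1/2,\,C_1/(1+C_1)\}$. The bound for $H(R/8)$ follows from \eqref{eq:flux} and $E(R/2)\le M$.
\end{proof}

\section{Minimizers have no defects near the boundary}

From now on $\Omega$ is a bounded Lipschitz domain. A \emph{minimizer with trace $g$} is a map that minimizes $\cE_1(\,\cdot\,;\Omega)$ among all maps in $H^1(\Omega;N)$ with trace $g$.

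There are $L\ge1$, $R_0>0$ and finitely many rotations with the following property: for each $y\in\de\Omega$, after moving $y$ to the origin and applying one of the rotations, $\Omega\cap\cC_{R_0}$ has the form considered in Section \ref{sec:min}. A rotation turns $W_\kappa$ into another integrand of the same type, and we use the worst of the finitely many resulting constants. If $g\in H^1(\de\Omega;N)$, a minimizer is a local minimizer in each of these cylinders, with $\kappa=1$. We write $E_y$, $D_y$, $F_y$, $H_y$ for the corresponding quantities.

\begin{theorem}[Complete boundary regularity]\label{thm:main}
Let $\Omega\subset\R^3$ be a bounded Lipschitz domain and let $g\in H^1(\de\Omega;N)$. There is $r_0>0$, depending only on $\Omega$, $N$, $W_1$ and $g$, such that every minimizer $u$ with trace $g$ is smooth in
\[
\Omega^{(r_0)}=\{x\in\Omega:\ \dist(x,\de\Omega)<r_0\}\,.
\]
If $g\in W^{1,q}(\de\Omega;N)$ for some $q>2$, then $u$ is of class $C^{0,\alpha}$ in the closure of $\Omega^{(r_0)}$, for some $\alpha=\alpha(\Omega,N,W_1,q)>0$. In this case $r_0$ and the H\"older norm of $u$ can be bounded in terms of $\Omega$, $N$, $W_1$, $q$ and $\|g\|_{W^{1,q}}$ only.
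\end{theorem}

\begin{proof}
Set $\delta(r)=\sup_{y\in\de\Omega}D_y(r)$. By the absolute continuity of the integral, $\delta(r)\to0$ as $r\to0$. Fix $R\le\min\{R_0,1\}$ with $\delta(R)\le1$, and put $\rho_j=16^{-j}R/8$. Iterating \eqref{eq:decay}, we obtain for all $y\in\de\Omega$
\begin{equation}\label{eq:iterate}
E_y(\rho_j)\le H_y(\rho_j)\le C_2\theta^j+C_1\sum_{i=0}^{j-1}\theta^{j-1-i}\delta(\rho_i)\,.
\end{equation}
The right-hand side tends to $0$, and it depends neither on $y$ nor on $u$. Since $E_y(r)\le16E_y(\rho_j)$ for $\rho_{j+1}\le r\le\rho_j$, we conclude that $E_y(r)\to0$ as $r\to0$, uniformly in $y$ and $u$.

Let $x\in\Omega$, let $d=\dist(x,\de\Omega)$ be small, and let $y\in\de\Omega$ satisfy $|x-y|=d$. The ball $B_d(x)$ lies in $\Omega$ and in the cylinder of radius $2d$ at $y$. Hence
\begin{equation}\label{eq:whitney}
e(x,d)\le2E_y(2d)+d^2\,.
\end{equation}
The right-hand side is at most $\e_0$ if $d<2r_0$, for a suitable $r_0$. Proposition \ref{prop:eps} then shows that $u$ is smooth near $x$.

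If $g\in W^{1,q}$, H\"older's inequality gives $\delta(r)\le Cr^{2-4/q}$, where from now on $C$ may depend also on $\Omega$, $q$ and $\|g\|_{W^{1,q}}$. Choose $\alpha\in(0,1/2]$ with $2\alpha\le2-4/q$ and $16^{-2\alpha}>\theta$. Then \eqref{eq:iterate} yields $E_y(r)\le Cr^{2\alpha}$. We claim that, if $r_0$ is small enough,
\[
\frac1\rho\int_{\Omega\cap B_\rho(x)}|\nabla u|^2\le C\rho^{2\alpha}\qquad\text{for all }x\in\Omega^{(2r_0)},\ 0<\rho\le r_0\,.
\]
For $\rho\ge d/2$ the left-hand side is at most $3E_y(3\rho)$. For $\rho<d/2$, by \eqref{eq:intdecay} and \eqref{eq:whitney}, it is at most $C(\rho/d)d^{2\alpha}\le C\rho^{2\alpha}$. This proves the claim. The H\"older estimate now follows from the Morrey--Campanato theorem in Lipschitz domains.
\end{proof}

\begin{corollary}\label{cor:OF}
Let $k_1,k_2,k_3>0$ and $k_4,q_0\in\R$, let $\Omega\subset\R^3$ be a bounded Lipschitz domain, and let $g\in H^1(\de\Omega;\Sph^2)$. Then the conclusions of Theorem \ref{thm:main} hold for all minimizers of the Oseen--Frank energy \eqref{eq:OF} with trace $g$. In particular, if $g$ is Lipschitz, every minimizer is H\"older continuous in a full neighborhood of $\de\Omega$ in $\overline\Omega$, and its singular set is a compact subset of $\Omega$.
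\end{corollary}

\begin{proof}
The expression $\tr(\nabla u)^2-(\dive u)^2$ is a linear combination of $2\times2$ minors of $\nabla u$, so its integral depends only on $g$. As in \cite{HKL1}, we may therefore replace the coefficient $k_2+k_4$ by $k=\min\{k_1,k_2,k_3\}$ without changing the minimizers.

For $\xi\in\R^{3\times3}$, let $\curl\xi$ be the curl of the map $x\mapsto\xi x$. If $|z|=1$, the quadratic part of the new integrand satisfies
\begin{multline*}
k_1(\tr\xi)^2+k_2(z\cdot\curl\xi)^2+k_3|z\times\curl\xi|^2+k\big(\tr(\xi^2)-(\tr\xi)^2\big)\\
\ge k\big(|\curl\xi|^2+\tr(\xi^2)\big)=k|\xi|^2\,.
\end{multline*}
It is polynomial in $z$, and the remaining terms are $2k_2q_0\,z\cdot\curl\xi+k_2q_0^2$. So the integrand has the form $W_1$, and Theorem \ref{thm:main} applies with $N=\Sph^2$.
\end{proof}

\begin{remark}
If $\de\Omega$ and $g$ are smooth, the higher boundary regularity theory of \cite{HKL1} now applies at every point of $\de\Omega$. Note also that our argument is local, so it applies on any open portion of the boundary where Dirichlet data are prescribed.
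\end{remark}

In higher dimensions $F$ is no longer monotone, and the method gives the following weaker conclusion. It improves by one the exponent $n-2$ that (F3) provides for an arbitrary $H^1$ map.

\begin{theorem}\label{thm:higher}
Let $n\ge4$, let $\Omega\subset\R^n$ be a bounded Lipschitz domain, and let $u$ be a minimizer with trace $g\in H^1(\de\Omega;N)$. Then
\[
\lim_{r\to0^+}r^{2-n}\int_{\Omega\cap B_r(y)}|\nabla u|^2\,dx=0\qquad\text{for $\Hau^{n-3}$-almost every }y\in\de\Omega\,.
\]
\end{theorem}

\begin{proof}
By Remark \ref{rem:flux}, in each chart $|\sigma|^2+|\nabla\gamma|^2$ is a locally integrable function of $x'\in\R^{n-1}$. By (F3), $F_y(r)+D_y(r)\to0$ for $\Hau^{n-3}$-almost every $y\in\de\Omega$. At such a point $E_y$ is bounded, by \eqref{eq:cacc2}. Proposition \ref{prop:cauchy} with $\e=1/2$ then gives
\[
\limsup_{r\to0}E_y(r)\le\tfrac12\limsup_{r\to0}E_y(r)<\infty\,,
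\]
so that $E_y(r)\to0$.
\end{proof}

\end{document}
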